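\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\allowdisplaybreaks

\begin{document}

\title{\bf A holding rate approach to the fractional $p$-Laplacian and the optimal regularity of its harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the interior regularity of solutions of $(-\Delta_p)^su=0$ in the range $p\ge 2/(1-s)$. There the solutions were known to be H\"older continuous of every order below $sp/(p-2)\le 1$. We prove that they have H\"older smoothness of order $p-1$, and that this order is optimal unless $p$ is an even integer. For even $p$ they are infinitely differentiable, and real analytic if $p>2/(1-s)$. The proof treats the long jumps of the operator as a non-local normal derivative with a positive holding rate.
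\end{abstract}

\section{Introduction}\label{s:intro}
Fix $d\ge 2$, $s\in(0,1)$ and $p>2$. Put $J(t)=|t|^{p-2}t$ and $k(z)=|z|^{-d-sp}$, and consider in an open set $D\subset\R^d$ the equation
\begin{equation}\label{e:main}
\LL u(x):=\int_{\R^d}J(u(x)-u(y))\,k(x-y)\,dy=0 .
\end{equation}
Up to a constant, $\LL$ is the fractional $p$-Laplacian $(-\Delta_p)^s$. Weak solutions of \eqref{e:main} are called $(s,p)$-harmonic functions.

Their H\"older continuity was proved in \cite{DKP16}. The exponent was raised to any number below $\min\{1,sp/(p-1)\}$ in \cite{BLS18}, and to any number below $\min\{1,sp/(p-2)\}$ in \cite{BDLMS25}. See \cite{BL17,DKLN25} for Sobolev regularity. Lipschitz continuity was obtained in \cite{BT25} for $sp>p-1$, and in \cite{BS25} for $sp>p-2$. Giovagnoli, Jesus and Silvestre \cite{GJS25} proved $C^{1,\alpha}$ regularity, for some $\alpha>0$, when $2\le p<2/(1-s)$. For $p>2$ this is again the range $sp>p-2$, in which the linearized operator has the positive order $sp-p+2$. In the remaining range
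\begin{equation}\label{e:range}
sp\le p-2,\qquad\text{that is,}\qquad p\ge \frac{2}{1-s},
\end{equation}
that source of regularity is absent. As far as we know, it has been open whether the solutions are then differentiable, or even locally Lipschitz.

Our first aim is to answer this question. Write $p-1=m+\theta$, where $m$ is an integer and $\theta\in(0,1]$. We prove in Theorem \ref{t:main} that, under \eqref{e:range}, every $(s,p)$-harmonic function in $B_2$ satisfies
$$
\|u\|_{C^{m,\theta}(B_{1/2})}\le C\bigg(\sup_{B_2}|u|+\Big(\int_{|y|>2}|u(y)|^{p-1}k(y)\,dy\Big)^{\frac1{p-1}}\bigg).
$$
Together with \cite{GJS25}, this gives interior $C^{1,\alpha}$ regularity for all $s\in(0,1)$ and all $p\ge2$.

Our second aim is to decide whether more is true. If $p$ is not an even integer, then the order $p-1$ cannot be increased, even for smooth compactly supported exterior data (Theorem \ref{t:sharp}). If $p$ is even, then all solutions are $C^\infty$, and they are real analytic when the inequality in \eqref{e:range} is strict (Theorem \ref{t:analytic}). The local equation behaves quite differently: for $p>2$, planar $p$-harmonic functions need not be $C^2$, cf.~\cite{IM89}.

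The method comes from Vondra\v{c}ek's treatment \cite{Von21} of the non-local normal derivative of \cite{DRV17}. That operator is evaluated at points from which the jump kernel has a finite total mass $\mu(x)$. It is shown in \cite{Von21} that division by $\mu$ turns the Dirichlet-to-Neumann map into a bounded operator $I-Q$, where $Q$ is a Markov kernel. Thus it describes a particle which is held for an exponential time and then jumps. We find the same structure in the interior of $D$ for \eqref{e:main}. A derivative $w$ of $u$ formally satisfies
$$
\mu(x)(I-Q)w(x)=0,\qquad \mu(x)=\int_{\R^d}J'(u(x)-u(y))\,k(x-y)\,dy,
$$
where $Q(x,dy)=\mu(x)^{-1}J'(u(x)-u(y))k(x-y)\,dy$. The holding rate $\mu$ is finite if $u$ is Lipschitz and $sp<p-2$. It is positive unless $u$ is constant on the whole space, and so it does not vanish at critical points of $u$. In the long jumps all derivatives can be moved to the kernel, and the short jumps obey a maximum principle. When $sp=p-2$ the rate may diverge logarithmically, and the divergence itself is used in the proof.

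Some other ingredients have predecessors. Using a positive zero order term to bound difference quotients is classical. Regularity for linear operators with logarithmically divergent jump rates was studied in \cite{KM17}. The treatment of large tails modulo polynomials follows an idea of \cite{DSV19}, and the proof of analyticity uses the parameter trick of \cite{Ang90}.

The paper proceeds as follows. Section \ref{s:prelim} separates the short jumps from the long ones and introduces a model equation with a holding rate bounded from below. Sections \ref{s:lip} and \ref{s:higher} contain the estimates for this equation. In Section \ref{s:main} we reduce \eqref{e:main} to it, and in Section \ref{s:sharp} we show that the result is optimal. The appendix deals with analyticity.

\section{Preliminaries on the operator}\label{s:prelim}
Throughout the paper we assume that
$$
\sigma:=p-2-sp\ge0,\qquad\text{so that}\qquad |z|^{p-2}k(z)=|z|^{\sigma-d}.
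$$
If $r=n+\alpha$ with an integer $n\ge0$ and $\alpha\in(0,1]$, we write $\CC^r=C^{n,\alpha}$. In particular, $\CC^1$ consists of Lipschitz functions. Set $q=p-1$ if $p$ is not an even integer. If $p$ is even, let $q$ be an arbitrary integer not smaller than $p-1$. In both cases $J\in\CC^q_{\rm loc}(\R)$. From now on $q=m+\theta$ with an integer $m\ge1$ and $\theta\in(0,1]$. We also put $\theta_n=\min\{1,q-n\}$ for $1\le n\le m$, and note that $\theta_1=\min\{1,p-2\}$. Differences are denoted by
$$
\delta_zu(x)=u(x)-u(x+z),\qquad \Delta_hu(x)=u(x+h)-u(x).
$$

A function $u\in W^{s,p}_{\rm loc}(D)$ with $\int|u(y)|^{p-1}(1+|y|)^{-d-sp}dy<\infty$ is \emph{$(s,p)$-harmonic} in $D$ if
$$
\iint J(u(x)-u(y))(\varphi(x)-\varphi(y))k(x-y)\,dy\,dx=0,\qquad \varphi\in C_c^\infty(D).
$$
This property is preserved by adding and multiplying by constants, and by translations and dilations. We use two published results.
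\begin{itemize}
\item[(R1)] By \cite{BDLMS25}, an $(s,p)$-harmonic function in $D$ belongs to $C^{0,\gamma}_{\rm loc}(D)$ for every $\gamma<sp/(p-2)$.
\item[(R2)] Let $v\in W^{s,p}_{\rm loc}(B_4)$, with $|v|\le1$ on $\R^d$, be a weak solution of $\LL v=f$ in $B_4$, where $|f|\le A$ and $A\ge1$. By \cite[Theorem 1.4]{BLS18}, for $R<4$ and $\gamma<sp/(p-1)$ we have $[v]_{C^{0,\gamma}(B_R)}\le CA^{1/(p-1)}$, with $C=C(d,s,p,\gamma,R)$.
\end{itemize}
If $u$ is locally H\"older continuous of an order larger than $sp/(p-1)$, then the integral in \eqref{e:main} converges absolutely and is continuous in $x$. By Fubini's theorem, the weak and the pointwise meanings of the equation then agree. The only purpose of (R1) is to ensure that \eqref{e:main} holds at every point of $D$.

Fix a radially non-increasing $\chi\in C_c^\infty(B_1)$ which equals $1$ on $B_{1/2}$. For $0<\rho\le1$ let
$$
k_\rho(z):=\big(k(z)-\tfrac12\big)\chi(z/\rho),\qquad \ell_\rho:=k-k_\rho .
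$$
Then $0\le k_\rho\le k{\bf 1}_{B_\rho}$, and $k_\rho\ge k/2$ on $B_{\rho/2}$. The function $\ell_\rho$ is smooth, and
\begin{equation}\label{e:ell}
\ell_\rho(z)\ge\ell_1(z)\asymp(1+|z|)^{-d-sp},\qquad |\nabla^j\ell_\rho(z)|\le C_j(\rho+|z|)^{-d-sp-j}.
\end{equation}
Define
$$
\LL_\rho u(x):=\int J(\delta_zu(x))k_\rho(z)\,dz,\qquad \NN_\rho(x,t):=\int J(t-u(y))\ell_\rho(x-y)\,dy .
$$
Thus $\LL u(x)=\LL_\rho u(x)+\NN_\rho(x,u(x))$. The second term is a non-linear counterpart of the non-local normal derivative, and $\partial_t\NN_\rho$ is its holding rate.

Call $u$ \emph{admissible} if $|u|\le1$ on $\overline B_5$ and $u\in C^{0,\gamma}(\overline B_5)$ for some $\gamma>sp/(p-1)$. If $u$ is admissible and $|\LL_1u|\le A$ in $B_4$, with $A\ge1$, then $|\LL(u{\bf 1}_{B_5})|\le A+C$ in $B_4$. Hence (R2) gives
\begin{equation}\label{e:holder}
[u]_{C^{0,\gamma}(B_R)}\le CA^{1/(p-1)},\qquad R<4,\quad \gamma<sp/(p-1).
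\end{equation}

In the next two sections $u$ is an admissible solution of the model equation
\begin{equation}\label{e:model}
\lambda\LL_1u(x)+F(x,u(x))=0,\qquad x\in B_4,
\end{equation}
where
\begin{equation}\label{e:hyp}
0<\lambda\le1,\qquad \|F\|_{\CC^q(B_4\times[-1,1])}\le\Lambda,\qquad \partial_tF\ge1/\Lambda .
\end{equation}
Constants there depend on $d,s,p,q,\Lambda$, and on the radii and H\"older exponents that are named, but not on $u$ or $\lambda$. We say that $u$ is \emph{controlled in $\CC^r$} if $\|u\|_{\CC^r(B_R)}$ is bounded by such a constant for every $R<4$.

More jumps can be moved into the second term of \eqref{e:model}. Set
$$
F_\rho(x,t):=F(x,t)+\lambda\int J(t-u(y))(k_1-k_\rho)(x-y)\,dy .
$$
With $N=sp+q+1$, we have for every $\rho\in(0,1]$
\begin{equation}\label{e:split}
\lambda\LL_\rho u(x)+F_\rho(x,u(x))=0,\qquad \|F_\rho\|_{\CC^q}\le C\rho^{-N},\qquad \partial_tF_\rho\ge1/\Lambda .
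\end{equation}
The last bound does not deteriorate as $\rho\to0$, because $k_1-k_\rho\ge0$.

\section{The holding rate and the Lipschitz estimate}\label{s:lip}
The following maximum principle concerns a particle which makes short jumps according to a kernel $a$, and leaves by a long jump at rate $\mu$.

\begin{lemma}\label{l:max}
Let $R\le4$, $\kappa\in(0,1]$ and $A,E>0$. Put $\psi(x)=R-|x|$, and let $v\in C(\overline B_R)$. Suppose that for every $x\in B_R$ and every $0<\rho\le\min\{1,\psi(x)/2\}$ there are a function $a\ge0$ and a number $\mu\ge1/\Lambda$ such that
$$
\int_{B_\rho}|z|a(z)\,dz\le A\rho^\kappa,\qquad \Big|\int_{B_\rho}\delta_zv(x)a(z)\,dz+\mu v(x)\Big|\le E\rho^{-N},
$$
where the second integral converges absolutely. Then $|v|\le CE\psi^{-N/\kappa}$ in $B_R$, with $C=C(A,\Lambda,\kappa,N)$.
\end{lemma}
\noindent{\bf Proof.} Let $L=N/\kappa$, and let $x$ be a maximum point of $\psi^L|v|$. We may assume that $x\in B_R$ and $v(x)>0$. For $|z|\le\psi(x)/2$,
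$$
v(x+z)\le v(x)\big(1-|z|/\psi(x)\big)^{-L}\le v(x)\big(1+C_L|z|/\psi(x)\big).
$$
Therefore
$$
\big(\Lambda^{-1}-C_LA\rho^\kappa/\psi(x)\big)v(x)\le E\rho^{-N}.
$$
Take $\rho=c\,\psi(x)^{1/\kappa}$, with $c$ so small that this value is allowed and $C_LAc^\kappa\le1/(2\Lambda)$. We get $\psi(x)^Lv(x)\le2\Lambda c^{-N}E$. \qed

\medskip
For $P=(P_1,P_2)\in\R^2$ let $\Theta(P):=\int_0^1J'((1-t)P_1+tP_2)\,dt$. Then $J(P_2)-J(P_1)=(P_2-P_1)\Theta(P)$, and
\begin{equation}\label{e:Theta}
\Theta(P)\asymp|P|^{p-2},\qquad |\Theta(P)-\Theta(P')|\le C|P-P'|^{\theta_1}(|P|+|P'|)^{p-2-\theta_1}.
\end{equation}

\begin{proposition}\label{p:lip}
The solution $u$ of \eqref{e:model} is controlled in $C^{0,1}$.
\end{proposition}
\noindent{\bf Proof.} Since $sp<p-1$, we can fix $\gamma<sp/(p-1)$ such that
$$
\kappa:=1+\gamma(p-2)-sp\in(0,1).
$$
Let $R<4$, $|h|\le(4-R)/4$ and $v=\Delta_hu$. Subtract \eqref{e:split} at $x$ from the same equation at $x+h$. This gives
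$$
\int_{B_\rho}\delta_zv(x)a(z)\,dz+\mu v(x)=F_\rho(x,u(x+h))-F_\rho(x+h,u(x+h)),
$$
where
$$
a(z)=\lambda\,\Theta(\delta_zu(x),\delta_zu(x+h))\,k_\rho(z),\qquad \mu=\int_0^1\partial_tF_\rho(x,u(x)+tv(x))\,dt .
$$
We have $\mu\ge1/\Lambda$, and the right-hand side is bounded by $C|h|\rho^{-N}$. Since $|\LL_1u|\le\Lambda/\lambda$, the estimate \eqref{e:holder} shows that
$$
a(z)\le C\lambda^{1-\frac{p-2}{p-1}}|z|^{\gamma(p-2)}k(z)\le C|z|^{\kappa-1-d}
$$
for $x\in B_R$ and $|z|\le (R-|x|)/2$. By Lemma \ref{l:max}, $|\Delta_hu(x)|\le C|h|(R-|x|)^{-N/\kappa}$. As $R<4$ was arbitrary, the claim follows. \qed

\section{Derivatives of the solution}\label{s:higher}
We first prove that the gradient is H\"older continuous. This is the only step in which the case $\sigma=0$ needs an additional argument. At each scale, either the kernel is weak, or that scale adds a definite amount to the holding rate.

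\begin{proposition}\label{p:c1}
The solution $u$ of \eqref{e:model} is controlled in $C^{1,\alpha}$ for every $\alpha\in(0,\theta_1)$.
\end{proposition}
\noindent{\bf Proof.} Fix $R<4$ and $\rho=(4-R)/8$. Let $x_0\in B_R$ and $0<|h|\le\rho$, and put
$$
w=\Delta_hu/|h|,\qquad U=(u,u(\cdot+h)).
$$
It suffices to show that the oscillation of $w$ on $B_r(x_0)$ is at most $Cr^\alpha$ for $r\le\rho$, uniformly in $h$ and $x_0$. We move $x_0$ to the origin and take all balls in this proof to be closed.

By Proposition \ref{p:lip}, on $B_{4\rho}$ we have $|w|\le C$, and $U$ has Lipschitz constant at most $C$. By \eqref{e:split}, for $x\in B_{2\rho}$,
\begin{equation}\label{e:w}
\int(w(x)-w(y))a(x,y)\,dy+b(x)w(x)=f(x),
\end{equation}
where $a(x,y)=\lambda\Theta(U(x)-U(y))k_\rho(x-y)$. The functions $b$ and $f$ are the averages of $\partial_tF_\rho$ and of $-|h|^{-1}h\cdot\nabla_xF_\rho$ over the segment from $(x,u(x))$ to $(x+h,u(x+h))$. Hence $b\ge1/\Lambda$, and $b$ and $f$ have $C^{0,\theta_1}$ norms at most $C$.

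For $j\ge0$ let $r_j=4^{1-j}\rho$, and define
$$
\omega_j=\operatorname*{osc}_{B_{r_j}}w,\qquad \phi_j=\frac1{r_j}\max_{B_{r_j}}|U-U(0)|,\qquad \mu_j=b(0)+\int_{|y|>r_j}a(0,y)\,dy .
$$
Then $\phi_j\le C$, and the rates $\mu_j\ge1/\Lambda$ are non-decreasing. Put $\vartheta=(\theta_1-\alpha)/2$.

\smallskip
\noindent{\it Step 1: an inequality for the oscillation.} Fix $j$ and let $r=r_{j+1}$. The function $w(x)-\omega_j(|x|/r-1)_+$ attains its maximum over $B_{r_j}$ at a point $x_+\in B_{2r}$. Thus
$$
w(x_+)\ge\max_{B_r}w,\qquad w(x_+)-w(y)\ge-\omega_j|x_+-y|/r\quad\text{for }y\in B_{r_j}.
$$
For $y\in B_{r_j}$ we have $|U(x_+)-U(y)|\le C\min\{|x_+-y|,r\phi_j\}$, and hence
$$
a(x_+,y)\le C\lambda(r\phi_j)^\vartheta|x_+-y|^{\sigma-\vartheta-d}.
$$
Since $\vartheta<1$, it follows that
$$
\int_{B_{r_j}}(w(x_+)-w(y))a(x_+,y)\,dy\ge-C\lambda r_j^\sigma\phi_j^\vartheta\omega_j .
$$

Next, let $r_{i+1}<|y|\le r_i$ with $0\le i<j$. Then $|x_+|\le|y|/2$ and $|w(x_+)-w(y)|\le\omega_i$. Moreover,
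$$
|U(x_+)-U(0)|\le C\min\{r,r_i\phi_i\},\qquad |k_\rho(x_+-y)-k_\rho(y)|\le Cr\,r_i^{-d-sp-1}.
$$
By \eqref{e:Theta},
$$
|a(x_+,y)-a(0,y)|\le C\lambda(r/r_i)^{\theta_1-\vartheta}\phi_i^\vartheta\,r_i^{\sigma-d}.
$$
Both kernels vanish for $|y|>r_0$. We insert these estimates into \eqref{e:w} at $x_+$ and obtain
$$
\mu_jw(x_+)-\int_{|y|>r_j}w(y)a(0,y)\,dy-f(0)\le E_j,
$$
where
$$
E_j=Cr_j^{\theta_1}+C\lambda\sum_{i=0}^j4^{-(\theta_1-\vartheta)(j-i)}r_i^\sigma\phi_i^\vartheta\omega_i .
$$
The same argument for $-w$ gives a point $x_-$ with $w(x_-)\le\min_{B_r}w$, at which the corresponding left-hand side is at least $-E_j$. Subtracting, we get $\mu_j\omega_{j+1}\le2E_j$. Therefore
\begin{equation}\label{e:rec}
\omega_{j+1}\le C4^{-\theta_1j}+C\sum_{i=0}^j4^{-(\theta_1-\vartheta)(j-i)}\epsilon_i\omega_i,\qquad \epsilon_i:=\frac{\lambda r_i^\sigma\phi_i^\vartheta}{\mu_i}\le C .
\end{equation}

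\smallskip
\noindent{\it Step 2: for every $\epsilon>0$, at most $C(\epsilon)$ indices satisfy $\epsilon_i>\epsilon$.} This is clear if $\sigma>0$. Let $\sigma=0$. Since $U$ is Lipschitz, $|U-U(0)|\ge r_l\phi_l/2$ on a subset of $B_{r_l}$ of measure at least $c(r_l\phi_l)^d$. Consequently,
\begin{align*}
\sum_{l=0}^i\phi_l^{p-2+d}&\le C\sum_{l=0}^ir_l^{-d-p+2}\int_{B_{r_l}}|U-U(0)|^{p-2}\,dy\\
&\le C\int_{B_{4\rho}}\frac{|U(y)-U(0)|^{p-2}}{\max\{|y|,r_i\}^{d+p-2}}\,dy .
\end{align*}
The regions $|y|\le r_i$ and $|y|\ge\rho/2$ contribute at most $C$ to the last integral. In the remaining region the integrand is at most $Ca(0,y)/\lambda$, because $sp=p-2$. Hence
$$
\lambda\sum_{l=0}^i\phi_l^{p-2+d}\le C\mu_i .
$$
If $\epsilon_i>\epsilon$, then $\phi_i^\vartheta\ge c\epsilon$ and $\mu_i\le C\lambda/\epsilon$. So if $i$ is the $n$-th index with $\epsilon_i>\epsilon$, then $n(c\epsilon)^{(p-2+d)/\vartheta}\le C/\epsilon$. This proves the claim.

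\smallskip
\noindent{\it Step 3: iteration.} Put $Y_j=\max_{i\le j}4^{\alpha i}\omega_i$. Since $\theta_1-\vartheta-\alpha=\vartheta$, the inequality \eqref{e:rec} gives
$$
4^{\alpha(j+1)}\omega_{j+1}\le C_1+C_1Y_j\sum_{i=0}^j4^{-\vartheta(j-i)}\epsilon_i .
$$
Choose $\epsilon$ such that $C_1\epsilon\sum_{n\ge0}4^{-\vartheta n}\le1/2$, and let
$$
g_j=C_1\sum_{i\le j,\ \epsilon_i>\epsilon}4^{-\vartheta(j-i)}\epsilon_i .
$$
By Step 2, $\sum_jg_j\le C$. The numbers $Z_j=\max\{Y_j,2C_1\}$ satisfy $Z_0\le C$ and $Z_{j+1}\le(1+g_j)Z_j$. Hence $\omega_j\le C4^{-\alpha j}$. \qed

\medskip
For higher derivatives we use the homogeneity of $J$. With $g_z:=\delta_zu/|z|$,
\begin{equation}\label{e:gz}
\LL_\rho u(x)=\int J(g_z(x))\,|z|^{p-1}k_\rho(z)\,dz,\qquad |z|^{p-1}k_\rho(z)\le|z|^{1+\sigma-d}.
\end{equation}
Suppose that $u$ is controlled in $C^{n,\alpha}$, where $1\le n\le m$ and $0<\alpha\le1$. Then, on interior balls, the derivatives of $g_z$ of order at most $n-1$ are bounded by $C$, and those of order $n$ are bounded by $C|z|^{\alpha-1}$. We may therefore differentiate \eqref{e:split} $n$ times under the integral sign. For $W=\partial^\beta u$ with $|\beta|=n$, the result is
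\begin{equation}\label{e:W}
\int\delta_zW(x)\,a(x,z)\,dz+\mu(x)W(x)=-S(x)-\lambda\int T_z(x)|z|^{p-1}k_\rho(z)\,dz,
\end{equation}
where
$$
a(x,z)=\lambda J'(g_z(x))|z|^{p-2}k_\rho(z),\qquad \mu(x)=\partial_tF_\rho(x,u(x))\ge1/\Lambda .
$$
The function $S$ is a sum of derivatives of $F_\rho$ of order at most $n$, evaluated at $(x,u(x))$ and multiplied by derivatives of $u$ of order at most $n-1$. The function $T_z$ vanishes if $n=1$. Otherwise it is a linear combination of the terms
$$
J^{(j)}(g_z)\prod_{i=1}^j\partial^{\beta_i}g_z,\qquad 2\le j\le n,\quad 1\le|\beta_i|\le n-1 .
$$
Note that $\int|z|a(x,z)\,dz\le C\rho$, so that Lemma \ref{l:max} is available with $\kappa=1$.

\begin{proposition}\label{p:higher}
The solution $u$ of \eqref{e:model} is controlled in $\CC^q$.
\end{proposition}
\noindent{\bf Proof.} By Proposition \ref{p:c1}, $u$ is controlled in $C^{1,\alpha}$ for some $\alpha>\theta_1/(1+\theta_1)$. Starting from this, we alternate the two steps below until we reach $C^{m,\theta}$. In both steps $R<4$, $|h|\le(4-R)/4$, and $x$ and $\rho$ are as in Lemma \ref{l:max}. All functions are then evaluated in $\overline B_{(R+4)/2}$.

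\smallskip
\noindent{\it Step 1: from $C^{n,\alpha}$ to $C^{n,\theta_n}$, for $n\le m$.} Apply $\Delta_h$ to \eqref{e:W}, and put $v=\Delta_hW$. The functions $S$ and $\mu$ have $C^{0,\theta_n}$ norms at most $C\rho^{-N}$. If $n\ge2$, then $g_z$ is uniformly Lipschitz, and so
$$
|\Delta_hT_z|\le C|h|^{\theta_n}|z|^{\alpha-1},\qquad |\Delta_hJ'(g_z)|\le C|h|^{\theta_n}.
$$
If $n=1$, then $|\Delta_hJ'(g_z)|\le C(|h||z|^{\alpha-1})^{\theta_1}$. In either case $|\delta_zW|\le C|z|^\alpha$, and
$$
\int|\Delta_ha(x,z)|\,|\delta_zW(x+h)|\,dz\le C|h|^{\theta_n}.
$$
For $n=1$ the integral converges because $\alpha+(\alpha-1)\theta_1>0$. Altogether,
$$
\Big|\int\delta_zv(x)a(x,z)\,dz+\mu(x)v(x)\Big|\le C|h|^{\theta_n}\rho^{-N}.
$$
Lemma \ref{l:max} shows that $u$ is controlled in $C^{n,\theta_n}$.

\smallskip
\noindent{\it Step 2: from $C^{n,1}$ to $C^{n+1,\epsilon}$, for $n<m$ and $\epsilon=\min\{1/2,q-n-1\}$.} Now the derivatives of $g_z$ of order at most $n$ are bounded by $C$, and their $C^{0,\epsilon}$ seminorms are at most $C|z|^{-\epsilon}$. Hence
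$$
\|J'(g_z)\|_{C^{0,1}}\le C,\qquad \|J'(g_z)\|_{C^{1,\epsilon}}+\|T_z\|_{C^{1,\epsilon}}\le C|z|^{-\epsilon},
$$
while $\|S\|_{C^{1,\epsilon}}+\|\mu\|_{C^{1,\epsilon}}\le C\rho^{-N}$. Apply $\Delta_h^2$ to \eqref{e:W}, using
$$
\Delta_h^2(fg)=f\Delta_h^2g+2\Delta_hf\,\Delta_hg(\cdot+h)+\Delta_h^2f\,g(\cdot+2h).
$$
Since $W$ is Lipschitz, $|\delta_zW|\le C|z|$ and $|\Delta_h\delta_zW|\le C|h|^\epsilon|z|^{1-\epsilon}$. Thus every error term under an integral sign is at most $C|h|^{1+\epsilon}|z|^{1-\epsilon+\sigma-d}$. For $v=\Delta_h^2W$ we obtain
$$
\Big|\int\delta_zv(x)a(x,z)\,dz+\mu(x)v(x)\Big|\le C|h|^{1+\epsilon}\rho^{-N}.
$$
By Lemma \ref{l:max}, $|\Delta_h^2W|\le C|h|^{1+\epsilon}$ on interior balls. The characterization of $C^{1,\epsilon}$ by second differences shows that $u$ is controlled in $C^{n+1,\epsilon}$. \qed

\section{The interior estimate}\label{s:main}
The holding rate of a non-constant solution of \eqref{e:main} is positive, but it may be very small compared with the tail of the solution. To get a uniform estimate, we choose at each point a scale at which \eqref{e:hyp} holds with a universal $\Lambda$. Let
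$$
\|u\|_*:=\sup_{B_2}|u|+\Big(\int_{|y|>2}|u(y)|^{p-1}k(y)\,dy\Big)^{1/(p-1)} .
$$

\begin{theorem}\label{t:main}
Let $p\ge2/(1-s)$, and let $u$ be $(s,p)$-harmonic in $B_2$. Then
$$
\|u\|_{\CC^{p-1}(B_{1/2})}\le C(d,s,p)\|u\|_* .
$$
If $p$ is an even integer, then $u\in C^\infty(B_2)$, and $\|u\|_{C^n(B_{1/2})}\le C(d,s,p,n)\|u\|_*$ for every $n$.
\end{theorem}
\noindent{\bf Proof.} We may assume that $\|u\|_*\le1$, and it is enough to bound $\|u\|_{\CC^q(B_{1/2})}$. Constants now depend only on $d,s,p,q$. Fix $x_0\in B_1$, put $A_0=2\cdot10^q$, and let
$$
r:=\sup\Big\{\tau\in(0,\tfrac1{10}]:\ \max_{\overline B_\tau(x_0)}|u-u(x_0)|\ge A_0\tau^q\Big\},
$$
with $r=0$ if the set is empty. Then
\begin{equation}\label{e:growth}
|u(x)-u(x_0)|\le A_0\max\{r,|x-x_0|\}^q,\qquad |x-x_0|<1 .
\end{equation}
Suppose for the moment that $r>0$, and define
$$
v(y):=\frac{u(x_0+ry)-u(x_0)}{A_0(5r)^q}.
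$$
This function is $(s,p)$-harmonic in $B_{10}$ and admissible. By the choice of $r$, we have $v(0)=0$ and $\max_{\overline B_1}|v|=5^{-q}$. Fix an integer $n_0\ge q(p-1)+1$. Using \eqref{e:growth} for $|y|<1/r$ and $\|u\|_*\le1$ for $|y|\ge1/r$, we get
\begin{equation}\label{e:moment}
\int|v(y)|^{p-1}(1+|y|)^{-d-sp-n_0}\,dy\le C .
\end{equation}
Let
$$
G(x,t):=\int J(t-v(y))\ell_1(x-y)\,dy,\qquad M:=1+\int\frac{|v(y)|^{p-2}}{(1+|y|)^{d+sp}}\,dy<\infty .
$$
Then $\LL_1v(x)+G(x,v(x))=0$ in $B_4$. We claim that on $B_4\times[-1,1]$
\begin{equation}\label{e:G}
\|G\|_{\CC^q}\le CM,\qquad \partial_tG\ge cM .
\end{equation}

\smallskip
\noindent{\it The upper bound.} The function $t\mapsto J(t-\tau)-J(-\tau)$ has $\CC^q([-1,1])$ norm at most $C(1+|\tau|)^{p-2}$. Put $f(x)=G(x,0)$. By \eqref{e:ell}, $\|G-f\|_{\CC^q}\le CM$. By \eqref{e:moment}, $|\nabla^{n_0}f|\le C$. So there is a polynomial $P$ of degree less than $n_0$ with $\|f-P\|_{C^{n_0}(B_4)}\le C$. It remains to show that $\sup_{B_4}|P|\le CM$.

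Let $B_\epsilon(x_1)\subset B_4$. The function $v(x)-3|x-x_1|/\epsilon$ attains its maximum over $\overline B_5$ at a point $x_+\in B_\epsilon(x_1)$. There $\delta_zv(x_+)\ge-3|z|/\epsilon$ for $|z|<1$. Since $p-1>sp$, this gives $\LL_1v(x_+)\ge-C_\epsilon$, and the equation yields $f(x_+)\le C_\epsilon M$. In the same way, $f\ge-C_\epsilon M$ at some point of $B_\epsilon(x_1)$. By continuity, the ball contains a point where $|f|\le C_\epsilon M$.

Every point of $B_4$ lies within $2\epsilon$ of such a point. Also, $\sup_{B_4}|\nabla P|\le C'\sup_{B_4}|P|$ with $C'=C'(d,n_0)$. Therefore
$$
\sup_{B_4}|P|\le C_\epsilon M+C+2\epsilon C'\sup_{B_4}|P|,
$$
and we choose $\epsilon$ small.

\smallskip
\noindent{\it The lower bound.} By \eqref{e:ell},
\begin{equation}\label{e:Gt}
\partial_tG(x,t)\ge c\int|t-v(y)|^{p-2}(1+|y|)^{-d-sp}\,dy\ge c'M-C .
\end{equation}
This suffices if $M\ge M_0:=2C/c'$. If $M<M_0$, then the upper bound gives $|\LL_1v|\le CM_0$. By \eqref{e:holder}, $v$ has a uniform modulus of continuity in $B_2$. Since $v$ takes two values in $\overline B_1$ which differ by $5^{-q}$, for every $t$ there is a ball of fixed radius in $B_2$ on which $|t-v|\ge5^{-q}/4$. The first inequality in \eqref{e:Gt} now gives $\partial_tG\ge c\ge cM/M_0$. This proves \eqref{e:G}.

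\smallskip
We divide the equation by $M$. Then $v$ solves \eqref{e:model} with $\lambda=1/M$ and $F=G/M$, and \eqref{e:hyp} holds with a universal $\Lambda$. By Proposition \ref{p:higher}, $\|v\|_{\CC^q(B_1)}\le C$. In terms of $u$,
$$
|\nabla^ju(x_0)|\le Cr^{q-j}\quad(1\le j\le m),\qquad [\nabla^mu]_{C^{0,\theta}(B_r(x_0))}\le C .
$$
Let $P_{x_0}$ be the Taylor polynomial of $u$ at $x_0$ of degree $m$. If $r=0$, put $P_{x_0}=u(x_0)$. In both cases $P_{x_0}$ has bounded coefficients, and
$$
|u(x)-P_{x_0}(x)|\le C|x-x_0|^q,\qquad |x-x_0|<1 .
$$
For $|x-x_0|<r$ this is Taylor's formula. For $|x-x_0|\ge r$ it follows from \eqref{e:growth} and the bounds on $\nabla^ju(x_0)$.

Finally, let $x_0,x_1\in B_1$ and $\tau=|x_0-x_1|<1/2$. Then $|P_{x_0}-P_{x_1}|\le C\tau^q$ on $B_\tau(x_0)$, and hence $|\nabla^j(P_{x_0}-P_{x_1})(x_0)|\le C\tau^{q-j}$ for $j\le m$. These are Whitney's conditions, and they give $\|u\|_{C^{m,\theta}(B_{1/2})}\le C$. \qed

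\section{Optimality of the exponent}\label{s:sharp}
In this section $p$ is not an even integer, so that $q=p-1$. The function $J$ is singular at zero. A level set of positive measure, however distant, passes this singularity on to the solution.

\begin{lemma}\label{l:level}
Let $u$ be $(s,p)$-harmonic near the origin, with $u(0)=0$ and $\nabla u(0)\ne0$. If $Z=\{y\in\R^d:u(y)=0\}$ has positive measure, then $u\notin\CC^{q+\epsilon}(B_r)$ for all $\epsilon,r>0$.
\end{lemma}
\noindent{\bf Proof.} Suppose that $u$ is $(s,p)$-harmonic and of class $\CC^{q+\epsilon}$ in $B_{2r}$, with $r\le1$. We may assume that $\epsilon<1$, and that $\theta+\epsilon\le1$ if $\theta<1$. Choose a unit vector $e$ with $\xi:=\partial_eu(0)>0$. For small $h>0$ put
$$
\DD_hg:=h^{-\theta}\big(g(2he)-3g(0)+2g(-he)\big).
$$
Then $|\DD_hg|\le C[g]_{C^{0,\theta}}$. Call $g$ \emph{regular} if near the origin it is of class $C^{0,\theta+\epsilon}$ when $\theta<1$, and of class $C^1$ when $\theta=1$. For a regular $g$ we have $\DD_hg\to0$ as $h\to0$. We apply $\DD_h\partial_e^m$ to the identity $\LL_\rho u(x)+\NN_\rho(x,u(x))=0$, where $\rho\le r$.

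Consider first the short jumps. We claim that $\|J(g_z)\|_{\CC^q(B_r)}\le C|z|^{\epsilon-1}$ for $|z|<r$. We have $\|g_z\|_{\CC^q(B_r)}\le C|z|^{\epsilon-1}$. If $q\ge2$, then $g_z$ is uniformly Lipschitz and uniformly bounded in $\CC^{q-1}$, and the claim follows from the chain rule. If $q<2$, then $m=1$ and $|\nabla g_z|\le C|z|^{\theta+\epsilon-1}$. Hence
$$
[J'(g_z)\nabla g_z]_{C^{0,\theta}}\le C|z|^{\epsilon-1}+C|z|^{(1+\theta)(\theta+\epsilon-1)}\le C|z|^{\epsilon-1},
$$
which proves the claim. By \eqref{e:gz},
\begin{equation}\label{e:short}
|\DD_h\partial_e^m\LL_\rho u|\le C\rho^\epsilon,
\end{equation}
with $C$ independent of $h$ and $\rho$.

For the long jumps, fix $y$ and expand $\partial_e^m[J(u(x)-u(y))\ell_\rho(x-y)]$ as a function of $x$. If $y\notin Z$, all terms are regular. If $y\in Z$, all terms are regular except
$$
J^{(m)}(u(x))\,(\partial_eu(x))^m\,\ell_\rho(x-y).
$$
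Here $J^{(m)}(t)=c_p|t|^\theta({\rm sgn}\,t)^{m+1}$ with $c_p>0$. So $\DD_h$ of this term converges to $c_*\ell_\rho(y)$, where
$$
c_*=c_p\,\xi^{m+\theta}\big(2^\theta+2(-1)^{m+1}\big).
$$
This number could vanish only for $\theta=1$ and even $m$, that is, for even $p$. The $C^{0,\theta}$ norm in $x$ of the whole expression is at most $C_\rho(1+|u(y)|)^{p-1}(1+|y|)^{-d-sp}$. Dominated convergence and \eqref{e:short} therefore give
$$
0<|c_*|\int_Z\ell_1(y)\,dy\le|c_*|\int_Z\ell_\rho(y)\,dy\le C\rho^\epsilon .
$$
This is impossible for small $\rho$. \qed

\begin{theorem}\label{t:sharp}
Let $p\ge2/(1-s)$, and suppose that $p$ is not an even integer. There is a bounded $(s,p)$-harmonic function in $B_1$, with exterior data in $C_c^\infty(\R^d\setminus\overline B_1)$, which is not of class $\CC^{p-1+\epsilon}$ near the origin for any $\epsilon>0$.
\end{theorem}
\noindent{\bf Proof.} Take a non-zero $g\in C_c^\infty(\R^d\setminus\overline B_1)$ which is odd in $x_1$ and satisfies $x_1g\ge0$. Let $u$ minimize $\iint|u(x)-u(y)|^pk(x-y)\,dy\,dx$ among functions in $W^{s,p}(\R^d)$ which equal $g$ outside $B_1$. The minimizer is unique by strict convexity, and it is $(s,p)$-harmonic in $B_1$. By uniqueness it is bounded by $\|g\|_\infty$ and odd in $x_1$.

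Let $H=\{x_1>0\}$, and let $\bar y$ be the reflection of $y$ in $\partial H$. The energy of $u$ equals
$$
2\iint_{H\times H}\big(|u(x)-u(y)|^pk(x-y)+|u(x)+u(y)|^pk(x-\bar y)\big)\,dy\,dx .
$$
Since $k(x-y)\ge k(x-\bar y)$, the energy does not increase when $u$ is replaced by $({\rm sgn}\,x_1)|u|$. Hence $x_1u\ge0$.

We have $u(0)=0$, and $u$ vanishes outside a bounded set. By Lemma \ref{l:level}, it remains to show that $\nabla u(0)\ne0$. Suppose otherwise. By Theorem \ref{t:main}, $u$ is of class $C^{1,\alpha}$ near the origin for some $\alpha>0$, and so $|u(y)|\le C|y|^{1+\alpha}$ there. Differentiate the equation with respect to $x_1$ at the origin. For small $\rho$ we get
$$
\partial_1\LL_\rho u(0)+\int J(u(y))\,\partial_1\ell_\rho(y)\,dy=0 .
$$
The first term is $O(\rho^\alpha)$ by \eqref{e:gz}. The integral over $B_\rho$ is $O(\rho^{(1+\alpha)(p-1)-sp-1})$, which also tends to zero. The remaining part is
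$$
-(d+sp)\int_{|y|>\rho}J(u(y))\,y_1|y|^{-d-sp-2}\,dy\le-(d+sp)\int J(g(y))\,y_1|y|^{-d-sp-2}\,dy<0 .
$$
Letting $\rho\to0$ gives a contradiction. \qed

\begin{remark}
The results above say nothing about $1<p<2$, or about the optimal exponent for $2<p<2/(1-s)$. For even $p=2/(1-s)$ we have proved $C^\infty$ regularity, but we do not know whether the solutions are analytic.
\end{remark}

\section{Appendix: Analyticity when $p$ is even}\label{s:analytic}
When $\sigma>0$, the linearized operator is bounded and has exactly the form $\mu(I-Q)$. If $J$ is also a polynomial, the analytic implicit function theorem applies.

\begin{theorem}\label{t:analytic}
Let $p>2/(1-s)$ be an even integer. Then every $(s,p)$-harmonic function in $D$ is real analytic in $D$.
\end{theorem}
\noindent{\bf Proof.} By Theorem \ref{t:main}, the function $u$ is smooth in $D$. We may assume that it is not a.e.\ constant on $\R^d$. After a translation and a dilation, it suffices to prove analyticity at the origin when $\overline B_4\subset D$ and $u$ is not a.e.\ constant outside $B_2$.

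Take $\eta\in C_c^\infty(B_1)$ equal to $1$ near the origin, and $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. For small $\tau\in\R^d$, the map $\Psi_\tau(x)=x+\eta(x)\tau$ is a diffeomorphism which is the identity outside $B_1$. By a change of variables, $u_\tau=u\circ\Psi_\tau$ satisfies
$$
\int J(u_\tau(x)-u_\tau(y))K_\tau(x,y)\,dy=0,\qquad x\in B_2,
$$
where $K_\tau(x,y)=k(\Psi_\tau(x)-\Psi_\tau(y))(1+\tau\cdot\nabla\eta(y))$. Let $X$ be the Banach space of functions in $C^1(\R^d)$ which vanish outside $B_2$. For $\varphi\in X$ set
$$
\Phi(\tau,\varphi)(x):=\zeta(x)\int J\big((u+\varphi)(x)-(u+\varphi)(y)\big)K_\tau(x,y)\,dy+(1-\zeta(x))\varphi(x).
$$
Then $\Phi(\tau,u_\tau-u)=0$, and $u_\tau-u\to0$ in $X$ as $\tau\to0$.

We check that $\Phi$ is an analytic map into $X$ near $(0,0)$. Write $K_\tau(x,x+z)=k(z)H(\tau,x,z)$. Put $\omega=z/|z|$ and $\beta=(\eta(x+z)-\eta(x))/|z|$. Then
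$$
H=\big(1+2\beta\,\omega\cdot\tau+\beta^2\,\tau\cdot\tau\big)^{-(d+sp)/2}\big(1+\tau\cdot\nabla\eta(x+z)\big).
$$
This function extends holomorphically to small $\tau\in{\mathbb C}^d$, and $H$ and $\nabla_xH$ are uniformly bounded. Split $k=k\chi+k(1-\chi)$, and let $\varphi$ range over a bounded set in the complexification of $X$.
\begin{itemize}
\item In the first part we integrate in $z$. The integrand and its $x$-gradient are bounded by $C|z|^{\sigma-d}{\bf 1}_{B_1}(z)$.
\item In the second part we integrate in $y$. They are then bounded by $C(1+|u(y)|)^{p-1}(1+|y|)^{-d-sp}$.
\end{itemize}
Both bounds are integrable. Hence $\Phi$ is locally bounded, holomorphic in $\tau$ and polynomial in $\varphi$, and so it is analytic.

Let $a(x,y)=J'(u(x)-u(y))k(x-y)$ and $\mu(x)=\int a(x,y)\,dy$. Since $\sigma>0$ and $u$ is smooth, $\mu\in C^1(\overline B_2)$. Moreover, $\int_{|y|>2}a(x,y)\,dy>0$ for every $x\in \overline B_2$, because $u$ is not a.e.\ constant outside $B_2$. So $\nu:=\zeta\mu+1-\zeta$ is a $C^1$ function bounded away from zero, and
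$$
\partial_\varphi\Phi(0,0)=\nu(I-Q),\qquad Q\varphi(x):=\frac{\zeta(x)}{\nu(x)}\int a(x,y)\varphi(y)\,dy .
$$
The operator $Q$ is compact on $X$. Indeed, its part with the kernel $k_\rho$ has norm $O(\rho^\sigma)$, and its part with $\ell_\rho$ maps $X$ boundedly into $C^2$. Further, $Q{\bf 1}_{B_2}<1$ at every point. Looking at a maximum point of $|\varphi|$, we see that $\varphi=Q\varphi$ implies $\varphi=0$. By the Fredholm alternative, $\nu(I-Q)$ is invertible on $X$.

The analytic implicit function theorem now shows that $\tau\mapsto u_\tau-u\in X$ is analytic near $\tau=0$. Since $u_\tau(0)=u(\tau)$, the function $u$ is analytic at the origin. \qed

\begin{remark}
Under the assumptions of Theorem \ref{t:analytic}, two $(s,p)$-harmonic functions in a connected open set $D$ which agree to infinite order at one point coincide in $D$. See \cite{KLZ22} for the role of unique continuation in inverse problems for this operator.
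\end{remark}

\begin{thebibliography}{99}
\bibitem{Ang90} S.~B.~Angenent, Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A} {\bf 115} (1990), 91--107.

\bibitem{BS25} A.~Biswas and A.~Sen, Improved H\"older regularity of fractional $(p,q)$-Poisson equation with regular data. Preprint, 2025.

\bibitem{BT25} A.~Biswas and E.~Topp, Lipschitz regularity of fractional $p$-Laplacian. \emph{Ann. PDE} {\bf 11} (2025).

\bibitem{BDLMS25} V.~B\"ogelein, F.~Duzaar, N.~Liao, G.~Molica Bisci and R.~Servadei, Regularity for the fractional $p$-Laplace equation. \emph{J. Funct. Anal.} {\bf 289} (2025).

\bibitem{BL17} L.~Brasco and E.~Lindgren, Higher Sobolev regularity for the fractional $p$-Laplace equation in the superquadratic case. \emph{Adv. Math.} {\bf 304} (2017), 300--354.

\bibitem{BLS18} L.~Brasco, E.~Lindgren and A.~Schikorra, Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case. \emph{Adv. Math.} {\bf 338} (2018), 782--846.

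\bibitem{DKP16} A.~Di Castro, T.~Kuusi and G.~Palatucci, Local behavior of fractional $p$-minimizers. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 33} (2016), 1279--1299.

\bibitem{DKLN25} L.~Diening, K.~Kim, H.-S.~Lee and S.~Nowak, Higher differentiability for the fractional $p$-Laplacian. \emph{Math. Ann.} {\bf 391} (2025).

\bibitem{DRV17} S.~Dipierro, X.~Ros-Oton and E.~Valdinoci, Nonlocal problems with Neumann boundary conditions. \emph{Rev. Mat. Iberoam.} {\bf 33} (2017), 377--416.

\bibitem{DSV19} S.~Dipierro, O.~Savin and E.~Valdinoci, Definition of fractional Laplacian for functions with polynomial growth. \emph{Rev. Mat. Iberoam.} {\bf 35} (2019), 1079--1122.

\bibitem{GJS25} D.~Giovagnoli, D.~Jesus and L.~Silvestre, $C^{1+\alpha}$ regularity for fractional $p$-harmonic functions. Preprint, 2025.

\bibitem{IM89} T.~Iwaniec and J.~J.~Manfredi, Regularity of $p$-harmonic functions on the plane. \emph{Rev. Mat. Iberoam.} {\bf 5} (1989), 1--19.

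\bibitem{KLZ22} M.~Kar, Y.-H.~Lin and P.~Zimmermann, Determining coefficients for a fractional $p$-Laplace equation from exterior measurements. arXiv:2212.03057.

\bibitem{KM17} M.~Kassmann and A.~Mimica, Intrinsic scaling properties for nonlocal operators. \emph{J. Eur. Math. Soc.} {\bf 19} (2017), 983--1011.

\bibitem{Von21} Z.~Vondra\v{c}ek, A probabilistic approach to a non-local quadratic form and its connection to the Neumann boundary condition problem. arXiv:1909.10687.
\end{thebibliography}

\end{document}
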